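# Faithfulness of top local cohomology and the support of Matlis duals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the highest nonvanishing local cohomology module of a Noetherian domain containing a field is faithful. This answers Hochster's question in equal characteristic. We also determine the support of the Matlis dual of an arbitrary module over an arbitrary Noetherian local ring, proving a conjecture of Zöschinger, and we answer a related question of Simon. Together these results prove Hellus's conjecture for all local rings containing a field. In mixed characteristic, where the conjectures of Hellus and of Lyubeznik–Yıldırım fail, we prove corrected versions of both. The second holds for every regular local ring, ramified or not, and answers two questions of W. Zhang.

## 1. Introduction

Apart from rings of differential operators, rings are commutative and Noetherian. For an ideal $I\subseteq R$ and a module $N$, put $\operatorname{cd}(I,N)=\sup\{i: H^i_I(N)\neq0\}$. If $(R,\mathfrak m)$ is local, $E$ denotes the injective hull of $R/\mathfrak m$, and $M^\vee=\operatorname{Hom}_R(M,E)$.

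### The problems and what was known

**Hochster's question** [Ho, Question 6] asks whether $H^c_I(R)$ is faithful when $R$ is a local domain and $c=\operatorname{cd}(I,R)$. It is the domain case of a conjecture of Lynch [Ly], which fails for non-equidimensional rings [Ba, SW]. Datta, Switala and Zhang [DSZ] gave a counterexample in mixed characteristic.

For domains containing a field, the answer was known to be yes for regular rings (Huneke–Koh [HK], Lyubeznik [L]) and for strongly $F$-regular rings (Boix–Eghbali [BE1]). Hochster and Jeffries [HJ] proved it for pure subrings of regular domains, and in characteristic $p$ when $I$ is generated up to radical by $c$ elements. They left open the general case [HJ, Question 1.1], and in characteristic zero even the case of $c$ generators.

**Hellus's conjecture** ([He1]; [He2, Conjecture 1.2.2]) states that for $c\ge1$ elements $f_1,\dots,f_c$ of a local ring,
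$$\operatorname{Ass}_R H^c_{(f_1,\dots,f_c)}(R)^\vee=\{P\in\operatorname{Spec}R : H^c_{(f_1,\dots,f_c)}(R/P)\ne0\}.$$
The example of [DSZ] refutes it in mixed characteristic. To our knowledge it was open in every equal characteristic.

**The Lyubeznik–Yıldırım conjecture** [LY], which was motivated by Hellus's, states that $\operatorname{Supp}H^j_I(R)^\vee=\operatorname{Spec}R$ whenever $R$ is regular local, $I\neq0$ and $H^j_I(R)\ne0$. It was proved in characteristic $p$ in [LY], and recently in equal characteristic zero by Mahmutçepoğlu [M]; see also [BE2]. It fails in mixed characteristic [DSZ].

For a power series ring $R$ over a complete discrete valuation ring with uniformizer $\pi$, Zhang [Zh, Theorem 1.3] proved that the support contains $V(\pi)$. He assumed that the residue field is $F$-finite, that $I\not\subseteq(\pi)$, and that $\pi$ is not bijective on $H^j_I(R)$. He asked, for complete unramified $R$, whether the containment always holds, and which local cohomology modules have a dual with full support.

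**Zöschinger's conjecture** ([Z1]; see [HD]) states that $\operatorname{Supp}M^\vee$ is closed for every module $M$ over a local ring. Zöschinger proved this when $\operatorname{Ass}M^\vee$ is countable, among other cases. **Simon** asked whether $\operatorname{Supp}N=V(\operatorname{Ann}N)$ for every $\mathfrak m$-adically complete module $N$ ([Si]; see the introduction of [Z2]).

### Results

**Theorem A.** *Let $R$ be a domain containing a field, $I$ a proper ideal, and $c=\operatorname{cd}(I,R)$. Then $H^c_I(R)$ is faithful.*

*More generally, let $R$ be any ring containing a field, $N$ a finitely generated module with $N\ne IN$, and $c=\operatorname{cd}(I,N)$. Let $N'$ be the largest submodule of $N$ with $\operatorname{cd}(I,N')<c$. Then*
$$\operatorname{Ann}_RH^c_I(N)=\operatorname{Ann}_R(N/N').$$

For any $R$-module $M$, define the ideal
$$\mathfrak f(M)=\{r\in R: rM\text{ is finitely generated}\}.$$

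**Theorem B.** *Let $(R,\mathfrak m)$ be any local ring.*

1. *For every nonzero module $M$, we have $\operatorname{Supp}M^\vee=V(\mathfrak f(M))\cup\{\mathfrak m\}$. In particular, Zöschinger's conjecture holds.*
2. *For every $\mathfrak m$-adically complete and separated module $N$, we have $\operatorname{Supp}N=V(\operatorname{Ann}N)$.*

**Theorem C.** *Let $R$ be any local ring, $I$ an ideal, and $c\geq1$ an integer with $H^i_I(R)=0$ for all $i>c$. Then*
$$\operatorname{Ass}_RH^c_I(R)^\vee=\{P\in\operatorname{Spec}R: n\cdot H^c_I(R/P)\neq0\text{ for every integer }n\text{ with }n\cdot 1\notin P\}.$$
*If $R$ contains a field, this set is $\{P:H^c_I(R/P)\ne0\}$. In particular, Hellus's conjecture holds for all local rings containing a field.*

Throughout, $\Lambda$ denotes a field or a complete discrete valuation ring of mixed characteristic.

**Theorem D.** *Let $R$ be a local domain, $I\neq0$ an ideal, and $H=H^j_I(R)\neq0$. Assume that*

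* *(a) $j=\operatorname{cd}(I,R)$, or*
* *(b) $\widehat R\cong\Lambda[[x_1,\dots,x_n]]/(g)$ for some $\Lambda$ and $g$.*

*Then $\operatorname{Supp}H^\vee=V(\operatorname{Ann}H)$. This set is $\operatorname{Spec}R$, unless $R$ has mixed characteristic $(0,p)$ and a power of $p$ kills $H$. In that case it is a nonempty union of irreducible components of $V(p)$.*

By Cohen's structure theorem, every regular local ring satisfies (b). For Zhang's rings $V(p)=V(\pi)$ is irreducible. So the support is exactly $V(\pi)$ if a power of $\pi$ kills $H$, and is $\operatorname{Spec}R$ otherwise. This answers both of his questions. Theorem D also extends the theorems of [LY] and [M] from regular rings to hypersurface domains. Section 8 shows that it is sharp.

### Methods

There are two independent ingredients.

The first is that differential operators between *different* modules act on local cohomology. A singular domain $R$ may have few differential operators $R\to R$, but after completion it has many operators $R\to R/Q$. Our Lemma 3.1 is a version of the Noetherian operators of Ehrenpreis and Palamodov (see [Br] for an algebraic treatment). Maps that are linear over $R^{p^e}$ play a related role in [HJ].

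The second is a Baire category argument. Simon [Si] applied Baire's theorem to complete modules. Mahmutçepoğlu [M] combined it with Chevalley's lemma on Matlis duals of $D$-modules. Both [LY] and [M] compare the annihilators of $u$, $w$ and $u+w$. The new step is to choose $u$ at a point of continuity of the function $u\mapsto\operatorname{Ann}u$. This removes the need for regularity and for any extra structure on the module.

## 2. Standard facts

**(2.1)** If $H^i_I(R)=0$ for all $i>c$, then $H^i_I$ vanishes on all modules for $i>c$. Hence $H^c_I$ is right exact, and $H^c_I(N)\cong H^c_I(R)\otimes_RN$.

**(2.2)** If $L$ and $N$ are finitely generated and $\operatorname{Supp}L\subseteq\operatorname{Supp}N$, then $\operatorname{cd}(I,L)\le\operatorname{cd}(I,N)$ [DNT, Theorem 2.2]. In particular, the submodule $N'$ in Theorem A exists.

**(2.3)** Let $R$ be local. Then $M^\vee=\operatorname{Hom}_{\widehat R}(\widehat R\otimes M,E)$. By flatness, $r(\widehat R\otimes M)=\widehat R\otimes rM$ for $r\in R$. Faithful flatness therefore gives
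$$\operatorname{Ann}_RM=R\cap\operatorname{Ann}_{\widehat R}(\widehat R\otimes M),\qquad \mathfrak f_R(M)=R\cap\mathfrak f_{\widehat R}(\widehat R\otimes M).$$

**(2.4) Chevalley's lemma** [Mat, Exercise 8.7]. Let $J_1\supseteq J_2\supseteq\cdots$ be ideals of a complete local ring, with intersection $J$. For each $n$ there is an $i$ with $J_i\subseteq J+\mathfrak m^n$.

**(2.5) Differential operators.** An additive map $\delta:N\to L$ between modules over a ring $S$ is a *differential operator* if, for some $t$, all its $t$-fold iterated commutators with elements of $S$ vanish.

Such a map extends uniquely to a differential operator $N_f\to L_f$ for each $f\in S$; see [EGA, §16.8]. Indeed, let $K=\ker(S\otimes_{\mathbb Z}S\to S)$. The operators in question correspond to $S$-linear maps from $(S\otimes_{\mathbb Z}N)/K^t(S\otimes_{\mathbb Z}N)$ to $L$. On this module $f\otimes1-1\otimes f$ is nilpotent, so inverting $f\otimes1$ also inverts $1\otimes f$.

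Consequently $\delta$ induces a map of Čech complexes, and hence additive maps
$$H^i_I(\delta):H^i_I(N)\to H^i_I(L).$$
By uniqueness, these maps respect composition, and they are the usual maps when $\delta$ is linear.

**(2.6) The ring $D$.** Let $S=\Lambda[[x_1,\dots,x_n]]$. Let $\partial^{[\mu]}$ be the divided partial derivatives, so that $\partial^{[\mu]}x^\nu=\binom\nu\mu x^{\nu-\mu}$. Let $D=\bigoplus_\mu S\,\partial^{[\mu]}$ be the ring they generate over $S$. By (2.5), each $H^i_I(S)$ is a left $D$-module.

The ring $D$ has an anti-automorphism that fixes $S$ and sends $\partial^{[\mu]}$ to $(-1)^{|\mu|}\partial^{[\mu]}$. When $\Lambda$ has characteristic zero, this is the formal adjoint. For a field of characteristic $p$, it is the reduction modulo $p$ of the formal adjoint over a Cohen ring. So every right $D$-module can be regarded as a left $D$-module with the same underlying $S$-module.

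## 3. A separation lemma

**Lemma 3.1.** *Let $S=\Lambda[[x_1,\dots,x_n]]$, let $Q$ be a prime with $Q\cap\Lambda=0$, and write $s\mapsto\bar s$ for the map $S\to B=S/Q$. Let $N$ be a finitely generated $S$-module, and let $u\in N$ be nonzero in $N_Q$. Then there are a differential operator $\delta:N\to B$ and a nonzero $b\in B$ such that*
$$\delta(su)=b\,\bar s\qquad\text{for all }s\in S.$$
*If $N=S/J$, then moreover there is $\theta\in D$ with $\delta(s+J)=\overline{\theta(s)}$ for all $s\in S$.*

*Proof.* Let $C=B[[z_1,\dots,z_n]]$, and let $\Delta$ be the prime ideal $(z_1,\dots,z_n)C$. Consider the Taylor homomorphism
$$\tau:S\to C,\qquad \tau(s)=s(\bar x+z)=\sum_\mu\overline{\partial^{[\mu]}s}\;z^\mu .$$
We have $\tau(s)-\bar s\in\Delta$, so $\tau^{-1}(\Delta)=Q$.

The local homomorphism $\tau$ is flat. Indeed, $B$ is complete and the $\bar x_i$ lie in its maximal ideal, so $C$ is also the power series ring over $B$ in the elements $\tau(x_i)=\bar x_i+z_i$. These elements therefore form a regular sequence with quotient $B$. If $\Lambda$ is not a field, its uniformizer is a nonzerodivisor on $B$, because $Q\cap\Lambda=0$. Thus $\tau$ carries a regular system of parameters of $S$ to a regular sequence. The Koszul complex gives $\operatorname{Tor}_1^S(S/\mathfrak m_S,C)=0$, and the local criterion for flatness [Mat, Theorem 22.3] applies.

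It follows that $S_Q\to C_\Delta$ is faithfully flat. So $1\otimes u$ is nonzero in the finitely generated $C_\Delta$-module $Y=C_\Delta\otimes_{S}N$, where the tensor product is taken along $\tau$. By Krull's intersection theorem, there is $t\ge0$ with
$$1\otimes u\in\Delta^tY\setminus\Delta^{t+1}Y .$$
In $W=Y/\Delta^{t+1}Y$, the class of $1\otimes u$ is nonzero and is killed by $\Delta$.

The fraction field $F$ of the subring of constants $B$ lies in $C_\Delta$, so $W$ is an $F$-vector space. Choose an $F$-linear map $\lambda:W\to F$ with $\lambda(1\otimes u)\neq0$. The image of $C\otimes_SN$ in $W$ is finitely generated over $C/\Delta^{t+1}$, hence over $B$. After clearing denominators, we may assume that $\lambda$ maps this image into $B$. Define
$$\delta(v)=\lambda(1\otimes v)\quad(v\in N),\qquad b=\delta(u)\neq0 .$$

The iterated commutator of $\delta$ with $s_0,\dots,s_t\in S$ is
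$$v\longmapsto\lambda\Big(\prod_{i=0}^t(\tau(s_i)-\bar s_i)\otimes v\Big)=0 .$$
So $\delta$ is a differential operator. Since $\Delta$ kills $1\otimes u$ in $W$,
$$\delta(su)=\lambda(\tau(s)\otimes u)=\lambda(\bar s\otimes u)=b\,\bar s .$$
Finally, if $N=S/J$, take $\theta=\sum_{|\mu|\le t}a_\mu\partial^{[\mu]}$, where $a_\mu\in S$ lifts $\lambda(z^\mu\otimes1)$. ∎

## 4. Proof of Theorem A

**Proposition 4.1.** *Let $R$ contain a field, and let $L\subseteq N$ be finitely generated modules with $\operatorname{cd}(I,N)\le c$. If $H^c_I(L)\ne0$, then the map $H^c_I(L)\to H^c_I(N)$ is nonzero.*

*Proof.* Replace $R$ by $R/\operatorname{Ann}N$. By (2.2), we then have $H^i_I(R)=0$ for $i>c$. Localize at a prime in the support of $H^c_I(L)$ and complete. By flat base change, the hypotheses persist, and it suffices to prove the conclusion over the new ring. So we may assume that $R$ is a quotient of $S=k[[x_1,\dots,x_n]]$, with $k$ a field. Local cohomology of $R$-modules may be computed over $S$.

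A prime filtration of $L$ shows that $H^c_I(R/Q)\neq0$ for some $Q\in\operatorname{Supp}L$. Choose $Q$ maximal with this property, and put $B=R/Q$. Choose $u\in L$ that is nonzero in $L_Q\subseteq N_Q$. Let $\delta$ and $b$ be given by Lemma 3.1, applied to $N$, $u$ and the preimage of $Q$ in $S$.

The composite
$$R\xrightarrow{\ r\mapsto ru\ }L\hookrightarrow N\xrightarrow{\ \delta\ }B$$
is the $R$-linear map $r\mapsto b\bar r$, whose cokernel is $B/bB$. Every prime in the support of $B/bB$ strictly contains $Q$. By the maximality of $Q$ and a prime filtration, $H^c_I(B/bB)=0$. By (2.1) and (2.5), the composite
$$H^c_I(R)\to H^c_I(L)\to H^c_I(N)\xrightarrow{H^c_I(\delta)}H^c_I(B)$$
is therefore surjective. Its target is nonzero, so the middle map is nonzero. ∎

*Proof of Theorem A.* Let $a\in R$, and factor multiplication by $a$ as $N\twoheadrightarrow aN\hookrightarrow N$. By (2.2), applied to its kernel, the first map is surjective on $H^c_I$. Proposition 4.1 and (2.2) now give
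$$aH^c_I(N)=0\iff H^c_I(aN)=0\iff aN\subseteq N'.$$
This is the stated formula. If $N=R$ is a domain, every nonzero ideal has full support, so $N'=0$ by (2.2). ∎

## 5. Annihilators in arbitrary characteristic

A prime $P$ is *attached* to a module $H$ if $\operatorname{Ann}(H/PH)=P$. An attached prime contains $\operatorname{Ann}H$.

Every minimal prime $P$ of $\operatorname{Ann}H$ is attached to $H$. To see this, choose $s\notin P$ and $e\geq1$ with $sP^eH=0$. If $aH\subseteq PH$, then $sa^eH=0$, so $a\in P$.

**Proposition 5.1.** *Let $S=\Lambda[[x_1,\dots,x_n]]$ and let $J$ be an ideal of $S$. Let $H$ be either*

* *(i) $H^c_I(S/J)$, where $H^i_I(S/J)=0$ for all $i>c$, or*
* *(ii) $M/JM$, where $M$ is a left $D$-module.*

*Let $P\subseteq Q$ be primes containing $J$, with $P\cap\Lambda=Q\cap\Lambda$. If $Q$ is attached to $H$, then so is $P$.*

*Proof.* If $P\cap\Lambda\ne0$, reduce $\Lambda$, $S$, $J$, $M$ and $H$ modulo the uniformizer. This preserves the hypotheses, by (2.1) in case (i). It changes neither $H/PH$ nor $H/QH$. So we may assume $Q\cap\Lambda=0$.

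Suppose that $aH\subseteq PH$ for some $a\notin P$. Apply Lemma 3.1 to $N=S/P$ and $u=a+P$. We obtain a differential operator $\delta:S/P\to S/Q$ and an element $b\in S\setminus Q$ with
$$\delta\circ a=b\rho,$$
where $\rho:S/P\to S/Q$ is the projection. We show that $bH\subseteq QH$, which contradicts the assumption that $Q$ is attached.

In case (i), we have $H/PH=H^c_I(S/P)$ and $H/QH=H^c_I(S/Q)$, and $H^c_I(\rho)$ is surjective. Since $a$ kills $H^c_I(S/P)$, we get $b\,H^c_I(\rho)=H^c_I(\delta)\circ a=0$. Hence $b$ kills $H/QH$.

In case (ii), let $\theta\in D$ induce $\delta$. An operator $\sum s_\mu\partial^{[\mu]}$ that maps $S$ into $Q$ has all $s_\mu\in Q$: evaluate it on $x^\mu$ and use induction on $|\mu|$. Thus, with products taken in $D$,
$$\theta f\in QD\quad(f\in P),\qquad \theta a-b\in QD .$$
Since $aM\subseteq PM$, it follows that
$$bM\subseteq\theta aM+QM\subseteq\theta PM+QM\subseteq QM. \qquad ∎$$

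**Theorem 5.2.** *Let $R$ be a local ring of residue characteristic $p\ge0$, and let $H=H^j_I(R)$. Assume that $H^i_I(R)=0$ for all $i>j$, or that $\widehat R\cong\Lambda[[x_1,\dots,x_n]]/(g)$. Then every minimal prime of $\operatorname{Ann}H$ is a minimal prime of $(0)$ or of $pR$.*

*Proof.* Call a module *admissible* if the radical of its annihilator is an intersection, possibly empty, of minimal primes of $(0)$ and minimal primes of $pR$. We must show that $H$ is admissible.

By going down, minimal primes of $(0)$ and of $p\widehat R$ in $\widehat R$ contract to minimal primes of $(0)$ and of $pR$, respectively. By (2.3), we may therefore assume that $R$ is complete. Write $R=S/J$ with $S=\Lambda[[x_1,\dots,x_n]]$, and lift $I$ to $S$.

We first show that every module $H_0$ of type (i) or (ii) in Proposition 5.1 is admissible over $R$. Let $Q\subset S$ be a minimal prime of $\operatorname{Ann}_SH_0$, so that $Q$ is attached to $H_0$. If $Q\cap\Lambda=0$, choose $P\subseteq Q$ minimal over $J$. Otherwise choose $P\subseteq Q$ minimal over $J+pS$. In both cases $P\cap\Lambda=Q\cap\Lambda$, so $P$ is attached to $H_0$. Then $P\supseteq\operatorname{Ann}_SH_0$, and hence $P=Q$. This proves the theorem under the first assumption.

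Under the second assumption, take $J=(g)$. After adding a variable if necessary, we may assume $g\neq0$. Put $M=H^j_I(S)$ and $M'=H^{j+1}_I(S)$. There is an exact sequence
$$0\to M/gM\to H\to(0:_{M'}g)\to0 .$$
The left term is of type (ii).

For the right term, let $T=\operatorname{Hom}_{\mathbb Z}(M',\mathbb Q/\mathbb Z)$. This is a right $D$-module, and hence a left $D$-module by (2.6). The functor $\operatorname{Hom}_{\mathbb Z}(-,\mathbb Q/\mathbb Z)$ is faithfully exact, so it preserves annihilators and sends $(0:_{M'}g)$ to $T/gT$. Since $T/gT$ is of type (ii), the right term is admissible too.

Finally, $\sqrt{\operatorname{Ann}H}$ is the intersection of the radicals of the annihilators of the two outer terms. So $H$ is admissible. ∎

In particular, if $R$ is an equidimensional local ring containing a field, $I$ is proper and $c=\operatorname{cd}(I,R)$, then $\dim R/\operatorname{Ann}H^c_I(R)=\dim R$. This is Lynch's conjecture for such rings.

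## 6. The annihilator of a generic element

**Proposition 6.1.** *Let $(R,\mathfrak m)$ be a complete local ring. Let $N$ be a module with submodules $N_1\supseteq N_2\supseteq\cdots$ such that $N\to\varprojlim N/N_i$ is bijective. Assume that every element of every $N/N_i$ is killed by a power of $\mathfrak m$. Then there are $u\in N$ and integers $i,j$ with*
$$\mathfrak m^j(\operatorname{Ann}u)^2N_i=0 .$$

*Proof.* The cosets of the $N_i$ form a basis for a completely metrizable topology on $N$, so Baire's theorem applies. For $v\in N$ and $n\ge1$, put
$$A_n(v)=\operatorname{Ann}v+\mathfrak m^n .$$

*Step 1: each $A_n$ is locally constant on a dense open set.* Fix $v$ and $n$. The ideals $(N_i:_Rv)$ decrease and have intersection $\operatorname{Ann}v$. By (2.4), $(N_i:_Rv)\subseteq A_n(v)$ for some $i$. For $v'\in v+N_i$ we have
$$\operatorname{Ann}v'\subseteq(N_i:_Rv')=(N_i:_Rv).$$
Thus $A_n(v')\subseteq A_n(v)$ for all $v'$ near $v$.

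Since $R/\mathfrak m^n$ is Artinian, every nonempty open set $U$ contains a point $v$ for which $A_n(v)$ is minimal among the values of $A_n$ on $U$. Then $A_n$ is constant near $v$. So the set $G_n$ of points near which $A_n$ is constant is open and dense.

By Baire's theorem, we can choose $u\in\bigcap_nG_n$. Put $\mathfrak a=\operatorname{Ann}u$.

*Step 2: for every $w\in N$, a power of $\mathfrak m$ kills $\mathfrak a^2w$.* Fix $x\in\mathfrak m$. Let $K$ be the stable value of the increasing sequence of ideals $\operatorname{Ann}(x^ew)$. The hypothesis on the modules $N/N_i$ implies that $x^ew\to0$ as $e\to\infty$.

Fix $n$. Since $u\in G_n$, for large $e$ we have
$$\mathfrak a\subseteq A_n(u)=A_n(u+x^ew)=\operatorname{Ann}(u+x^ew)+\mathfrak m^n .$$
The ideal $\mathfrak a\cdot\operatorname{Ann}(u+x^ew)$ kills both $u$ and $u+x^ew$, so it kills $x^ew$. Multiplying the displayed inclusion by $\mathfrak a$ therefore gives
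$$\mathfrak a^2\subseteq K+\mathfrak m^n .$$
This holds for all $n$, so $\mathfrak a^2\subseteq K$ by Krull's intersection theorem. Hence a power of $x$ kills $\mathfrak a^2w$. Now let $x$ run through a finite generating set of $\mathfrak m$.

*Step 3.* By Step 2, $N$ is the union of the closed submodules $(0:_N\mathfrak m^j\mathfrak a^2)$, for $j\ge1$. By Baire's theorem, one of them has an interior point. Being a submodule, it contains some $N_i$. ∎

**Lemma 6.2.** *Every module $M$ over a local ring has a countably generated submodule $M'$ with $\mathfrak f(M')=\mathfrak f(M)$.*

*Proof.* Let $\mathcal C$ be the set of countably generated submodules of $M$. It is closed under countable sums, and $\mathfrak f$ reverses inclusions.

If $rM$ is not finitely generated, there are $m_1,m_2,\ldots\in M$ with $rm_i\notin\sum_{k<i}Rrm_k$ for all $i$. Then $r\notin\mathfrak f(\sum_i Rm_i)$. Hence $\mathfrak f(M)=\bigcap_{L\in\mathcal C}\mathfrak f(L)$.

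For each $n$, the ideals $\mathfrak f(L)+\mathfrak m^n$ with $L\in\mathcal C$ form a downward directed family. Since $R/\mathfrak m^n$ is Artinian, this family has a least member, attained at some $L_n$. Put $M'=\sum_nL_n$. For every $L\in\mathcal C$,
$$\mathfrak f(M')\subseteq\bigcap_n(\mathfrak f(L)+\mathfrak m^n)=\mathfrak f(L).$$
Thus $\mathfrak f(M')=\mathfrak f(M)$. ∎

*Proof of Theorem B.* (1) Let $r\in\mathfrak f(M)$ and $\varphi\in M^\vee$. Then $\varphi(rM)$ is a finitely generated submodule of $E$, so a power of $\mathfrak m$ kills $r\varphi$. It follows that $(M^\vee)_P=0$ whenever $P\ne\mathfrak m$ and $\mathfrak f(M)\not\subseteq P$. This proves the inclusion $\subseteq$.

For the reverse inclusion, $\mathfrak m\in\operatorname{Supp}M^\vee$ because $M^\vee\ne0$. It now suffices to find $\varphi\in M^\vee$ and $j$ with
$$\mathfrak m^j(\operatorname{Ann}\varphi)^2\subseteq\mathfrak f(M).\tag{$*$}$$
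Indeed, every prime $P\neq\mathfrak m$ containing $\mathfrak f(M)$ then contains $\operatorname{Ann}\varphi$, and so lies in $\operatorname{Supp}M^\vee$.

By (2.3), in proving $(*)$ we may assume that $R$ is complete. A homomorphism from a submodule of $M$ to $E$ extends to $M$, and extending it can only shrink its annihilator. So by Lemma 6.2 we may assume that $M$ is the union of a chain $M_1\subseteq M_2\subseteq\cdots$ of finitely generated submodules.

Put $N=M^\vee$ and $N_i=(M/M_i)^\vee$. Then $N/N_i=M_i^\vee$ is Artinian, and $N=\varprojlim N/N_i$. Proposition 6.1 gives $\varphi$, $i$ and $j$ such that $\mathfrak m^j(\operatorname{Ann}\varphi)^2$ kills $(M/M_i)^\vee$. This ideal then kills $M/M_i$, so it maps $M$ into the finitely generated module $M_i$. This proves $(*)$.

(2) We may assume $N\neq0$. The module $N=\varprojlim N/\mathfrak m^iN$ is an $\widehat R$-module, and Proposition 6.1 applies over $\widehat R$ with $N_i=\mathfrak m^iN$. It gives $u\in N$ and $e$ with $\mathfrak m^e(\operatorname{Ann}_Ru)^2N=0$.

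If $u=0$, we may replace it by any nonzero element. Then $\operatorname{Ann}_Ru\subseteq\mathfrak m$, so $(\operatorname{Ann}_Ru)^{e+2}N=0$. Therefore
$$V(\operatorname{Ann}N)\subseteq V(\operatorname{Ann}_Ru)\subseteq\operatorname{Supp}N\subseteq V(\operatorname{Ann}N). \qquad ∎$$

## 7. Proofs of Theorems C and D

*Proof of Theorem D.* By Theorem 5.2, each minimal prime of $\operatorname{Ann}H$ is $(0)$ or a minimal prime of $pR$. If $R$ contains a field, then $pR=0$. So either $H$ is faithful, or $R$ has mixed characteristic and $V(\operatorname{Ann}H)$ is a nonempty union of irreducible components of $V(p)$. In mixed characteristic, the second alternative holds exactly when a power of $p$ kills $H$.

Clearly $\operatorname{Supp}H^\vee\subseteq V(\operatorname{Ann}H)$. By Theorem B, equality follows once we show that $\mathfrak f(H)\subseteq P$ for each minimal prime $P$ of $\operatorname{Ann}H$. Such a $P$ has height at most one.

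Suppose that $sH$ is finitely generated for some $s\notin P$. Then $H^j_I(R_P)=H_P=(sH)_P$ is finitely generated over $R_P$. We claim that it is zero.

This is clear if $I\not\subseteq P$. If $I\subseteq P$, then since $I\ne0$, the ring $R_P$ is a one-dimensional domain and $IR_P$ is primary to its maximal ideal. The only nonzero module $H^i_I(R_P)$ is then $H^1_I(R_P)=\operatorname{Frac}(R)/R_P$, which is not finitely generated. This proves the claim.

Since $sH$ is finitely generated and $(sH)_P=0$, some $t\notin P$ kills $sH$. Then $ts\in\operatorname{Ann}H\subseteq P$, a contradiction. ∎

*Proof of Theorem C.* Put $H=H^c_I(R)$. A prime $P$ is associated to $H^\vee$ if and only if it lies in the support of
$$\operatorname{Hom}_R(R/P,H^\vee)\cong(H/PH)^\vee\cong H^c_I(R/P)^\vee .$$
The last module is also the Matlis dual of $H^c_I(R/P)$ over the domain $R/P$.

If $H^c_I(R/P)=0$, then $P$ belongs to neither side of the asserted equality. Otherwise $c=\operatorname{cd}(I,R/P)$, and $I(R/P)\neq0$ because $c\ge1$. By Theorem D(a), the dual has full support over $R/P$ if and only if no integer that is nonzero in $R/P$ kills $H^c_I(R/P)$. This proves the formula.

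If $R$ contains a field, every integer outside $P$ is a unit of $R$, which gives the second formula. Hellus's conjecture is the case where $I$ is generated by $c$ elements. ∎

## 8. An application and two examples

The following statement is due to Huneke and Koh [HK] in characteristic $p$, and to Lyubeznik [L] in equal characteristic zero. Theorem D extends it to all regular rings.

**Corollary 8.1.** *Let $R$ be a regular ring, and let $j$ exceed the height of every minimal prime of $I$. If $\operatorname{Hom}_R(R/I,H^j_I(R))$ is finitely generated, then $H^j_I(R)=0$.*

*Proof.* Suppose $H=H^j_I(R)\neq0$. Localize at a minimal prime of $\operatorname{Supp}H$ and complete. The hypotheses persist, and $I\ne0$ because $j>0$.

Now $H$ is supported only at $\mathfrak m$, and $\operatorname{Hom}_R(R/I,H)$ has finite length. Hence $H$ is Artinian, $H^\vee$ is finitely generated, and $H^\vee/IH^\vee$ has finite length. So $\operatorname{Supp}H^\vee\cap V(I)=\{\mathfrak m\}$.

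By Theorem D, $\operatorname{Supp}H^\vee\supseteq V(h)$, where $h$ is zero or a prime factor of $p$. Therefore $\dim R/I\le1$. The inequalities $\operatorname{ht}I<j\le\dim R$ then force $\dim R/I=1$ and $j=\dim R$. The Hartshorne–Lichtenbaum vanishing theorem gives $H=0$, a contradiction. ∎

**Example 8.2.** *Over a ramified regular local ring, the support need not contain all of $V(p)$.*

Let $A=\mathbb Z_2[[x_1,\dots,x_6]]$, and let $I_0$ be the Stanley–Reisner ideal of the six-vertex triangulation of the real projective plane. By [DSZ, §4], $\operatorname{cd}(I_0,A)=4$ and $H^4_{I_0}(A)\cong H^6_{(x)}(A/2A)$. Put
$$R=A[[y,z]]/(2-yz),\qquad I=I_0R+zR .$$
The ring $R$ is regular. By (2.1), $H^5_{I_0}(R)=0$ and $H^4_{I_0}(R)\cong H^6_{(x)}(R/2R)$. Hence
$$H^5_I(R)\cong\operatorname{coker}\big(H^4_{I_0}(R)\to H^4_{I_0}(R)_z\big)\cong H^7_{(x,z)}(R/2R)\cong H^7_{(x,z)}(R/yR).$$
The last isomorphism holds because $z$ kills $yR/2R$. Since $R/yR=\mathbb F_2[[x_1,\dots,x_6,z]]$, we get $H^5_I(R)^\vee\cong R/yR$. Its support is one of the two components of $V(2)=V(y)\cup V(z)$.

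**Example 8.3.** *Theorem D(b) does not extend to all domains of embedding codimension two.* For $R=k[[s^4,s^3t,st^3,t^4]]$ we have $H^1_{\mathfrak m}(R)\cong k$, whose Matlis dual is supported only at $\mathfrak m$.
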